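\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\title[Canonical rings of foliations]{Canonical rings of foliations and the index conjecture in Kodaira dimension zero}
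\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 37F75, 14K10}
\keywords{Foliations, canonical ring, global index, Iitaka volume}

\begin{document}

\begin{abstract}
We show that the section ring of any line bundle on a smooth projective $d$-fold is the canonical ring of a canonical foliation by curves, with nef canonical divisor, on a smooth projective variety of dimension $13d+7$. Consequently, the birational form of Shokurov's index conjecture, proved by Pereira for foliated surfaces, is false for foliations in higher dimension. Moreover, in a fixed dimension, every positive rational number is the Iitaka volume of a foliation, and the foliated Kodaira dimension is not deformation invariant. We also show that there is no effective Iitaka fibration for threefold foliations of Kodaira dimension one, and that volumes of generalized foliated surfaces do not satisfy the DCC.
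\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\C$. For a $\Q$-divisor $D$ on a normal projective variety $T$, let $R(T,D):=\bigoplus_{m\ge0}H^0(T,\lfloor mD\rfloor)$.

Our main result says that the canonical ring of a foliation can be any section ring, with a dimension bound that does not depend on the divisor.

\begin{thm}[Universality of foliated canonical rings]\label{thm:main}
Let $T$ be a smooth projective variety of dimension $d\ge1$, let $L$ be a line bundle on $T$, and let $n\ge 13d+7$. Then there are a smooth projective variety $X$ of dimension $n$ and a rank one foliation $\cF$ on $X$ with canonical singularities such that $K_{\cF}$ is nef and
\[
R(X,K_{\cF})\cong R(T,L)
\]
as graded $\C$-algebras.
\end{thm}

No positivity is assumed on $L$. Fractional coefficients with arbitrary denominators can also be allowed.

\begin{thm}[Universality of foliated canonical rings, fractional version]\label{thm:main-Q}
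Let $D$ be a $\Q$-Cartier $\Q$-divisor on a normal projective variety $T$ of dimension $d\ge1$, and let $n\ge13d+20$. Then the conclusion of Theorem~\ref{thm:main} holds with $R(T,D)$ in place of $R(T,L)$.
\end{thm}

Shokurov's global index conjecture has two forms. The numerical form asks for a bound on the order of a numerically trivial canonical divisor. The birational form asks for an integer $I$, depending only on the dimension, such that $\kappa=0$ implies $h^0(IK)\neq0$. For varieties, the existence of good minimal models reduces the second form to the first. For foliations, the second form is false.

\begin{cor}[Unbounded index in Kodaira dimension zero]\label{cor:index}
For all $n\ge20$ and $I\ge1$, there is a canonical rank one foliation $\cF$ on a smooth projective $n$-fold $X$ such that $K_{\cF}$ is nef and, for every $m\geq 0$,
\[
h^0(X,mK_{\cF})=\begin{cases}1&\text{if } I\mid m,\\0&\text{otherwise.}\end{cases}
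\]
\end{cor}

\begin{cor}\label{cor:others}
Consider canonical rank one foliations $\cF$ on smooth projective $n$-folds with $K_{\cF}$ nef.
\begin{enumerate}
\item If $n\ge33$, then every positive rational number is the Iitaka volume of such a foliation with $\kappa(K_{\cF})=1$. In particular, Iitaka volumes have no positive lower bound and do not satisfy the DCC.
\item If $n\ge46$, then the Iitaka volume can be irrational.
\item If $n\ge20$, then there is a smooth projective family of such foliations over a smooth curve $U$ whose Kodaira dimension is $0$ on a countable dense subset of $U$ and $-\infty$ on its complement.
\end{enumerate}
\end{cor}

The closest earlier results are the following.
\begin{enumerate}
\item Pereira \cite[Theorem 1]{Per05} proved the birational form of the index conjecture for foliated surfaces. Liu, Meng, and Xie stated the numerical form for foliations \cite[Conjecture 5.3]{LMX24}, and Liu and Qin \cite{LQ26} proved it in dimension three. For varieties, proofs of abundance and of the index conjecture were recently announced in \cite{OAI26a,OAI26b}. We do not use them.
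\item On surfaces, Hilbert modular foliations are not abundant, and the canonical ring of a foliation need not be finitely generated \cite{McQ08,Bru15}. Effective birationality fails for foliations of general type \cite{Lu25}, and on threefolds the null locus of $K_{\cF}$ need not be contractible \cite{CMS26}.
\item Brunella \cite{Bru01} proved that the Kodaira dimension is constant in families of surface foliations with reduced singularities.
\item Z.~Li \cite[Conjecture 1.6]{Li24} conjectured the DCC for Iitaka volumes of klt pairs. Birkar and Hacon \cite{BH22} showed that it fails for generalized pairs.
\end{enumerate}

The foliations used for Theorem~\ref{thm:main} already rule out an effective Iitaka fibration in dimension three, even when $K_{\cF}$ is semi-ample and the Iitaka volume is fixed.

\begin{thm}\label{thm:threefold}
For every $a\ge1$, there is a canonical rank one foliation $\cF$ on a smooth projective threefold $X$ such that $K_{\cF}$ is semi-ample, has Iitaka dimension $1$ and Iitaka volume $3$, and satisfies $h^0(X,mK_{\cF})=1$ for all $0\le m<a$.
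\end{thm}

Hacon--Langer \cite{HL21} and Cascini \cite[Section 3]{Cas21} asked whether volumes of foliations of general type satisfy the DCC; see \cite{HJLL24} for algebraic leaves of fixed volume. For varieties, the DCC persists after adding a nef Cartier divisor to the canonical divisor \cite{Bir21}. A separate construction shows that this extension fails for foliations.

\begin{thm}\label{thm:polarized}
Consider triples $(X,\cF,M)$, where $X$ is a projective klt surface, $\cF$ is a canonical foliation induced by a $\PP^1$-fibration, $M$ is an ample Cartier divisor, $M^2=K_{\cF}\cdot M=1$, and $K_{\cF}+M$ is nef. Then the closure of the set of volumes $\vol(K_{\cF}+M)$ contains $[2,\frac52]$.
\end{thm}

\begin{rem}
In Corollary~\ref{cor:index}, $K_{\cF}$ is not numerically trivial, so there is no conflict with \cite[Conjecture 5.3]{LMX24}. We also do not settle the question of Cascini, Hacon, and Langer itself: the foliations of Corollary~\ref{cor:others} are not of general type, and Theorem~\ref{thm:polarized} needs $M\ne0$. We have not tried to optimize the dimensions. It would be interesting to know whether the birational form of the index conjecture holds for threefold foliations.
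\end{rem}

\subsection*{Some ideas of the proof}
Liu and Qin bound the index by placing the foliation inside the Lie algebra of a semi-abelian variety. We let the semi-abelian variety move. A line subbundle $M^{-1}$ of the Lie algebra of a semi-abelian scheme defines a foliation on a compactification of that scheme, and its canonical divisor is the pullback of $M$ (Proposition~\ref{prop:foliation}).

This only produces line bundles that are quotients of a rather positive bundle. However, any line bundle $L$ is a subbundle of a globally generated bundle $\cQ$ of bounded rank, so it is enough to destroy the sections of $\Sym^m\cQ$ that do not come from $L^m$. For this we use one fixed rank two bundle $\cE$, which surjects onto the trivial bundle but has no section in any tensor power (Proposition~\ref{prop:base}). The bundle $\cE$ combines two classical examples: the non-split extension behind Serre's ruled surface \cite[Chapter VI, Section 3]{Har70}, and the absence of modular forms of weight $(k,0)$, which is the reason that Hilbert modular foliations are not abundant.

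\section{Preliminaries}\label{sec:prelim}

We write $\PP(\cV)$ for the projective bundle of rank one quotients of $\cV$. Pullbacks of vector bundles are omitted from the notation when the morphism is clear.

\begin{defn}
A \emph{rank one foliation} on a normal variety $X$ is a saturated rank one subsheaf $\cF\subset TX$, and $\cO_X(K_{\cF}):=\cF^\vee$. It is \emph{canonical} if $K_{\cF}$ is $\Q$-Cartier and $K_{\cF'}-\mu^*K_{\cF}\ge0$ for every proper birational morphism $\mu\colon X'\to X$ with $X'$ smooth, where $\cF'$ is the induced foliation.
\end{defn}

If a vector field $v$ generates $\cF$ locally, then the coefficient of a prime divisor $E$ in $K_{\cF'}-\mu^*K_{\cF}$ is $-\ord_E(v)$. Here $v$ is regarded as a meromorphic vector field on $X'$.

\begin{defn}
Let $D$ be a divisor of Iitaka dimension $\kappa\ge1$. Its \emph{Iitaka volume} is $\limsup_{m\to\infty}\kappa!\,h^0(mD)/m^{\kappa}$. The Kodaira dimension and the Iitaka volume of a canonical foliation $\cF$ are the Iitaka dimension and the Iitaka volume of $K_{\cF}$.
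\end{defn}

\begin{lem}\label{lem:euler}
Let $E$ be a smooth hypersurface in a germ of a complex manifold, and let $v$ be a holomorphic vector field vanishing along $E$. Then there is a holomorphic function $c$ on $E$ such that
\[
\left.\frac{v(g)}{g}\right|_E=c\cdot\ord_E(g)
\]
for every nonzero meromorphic function $g$.
\end{lem}
\begin{proof}
Let $s$ be an equation of $E$. Write $v=sv'$ and $g=s^kg_0$ with $\ord_E(g_0)=0$. Then $v(g)/g=k\,v'(s)+s\,v'(g_0)/g_0$, so we may take $c:=v'(s)|_E$.
\end{proof}

\begin{lem}\label{lem:tensor}
Let $Y$ be a projective variety and let $K$ be a line bundle with $H^0(Y,K^i)=0$ for all $i>0$. If $0\to K\to\cE\xrightarrow{p}\cO_Y\to0$ is a non-split exact sequence, then $H^0(Y,\cE^{\otimes j})=0$ for all $j>0$.
\end{lem}
\begin{proof}
The kernel of $p^{\otimes j}$ has a filtration whose graded pieces are positive powers of $K$, so it has no nonzero section. Hence a nonzero section $\sigma$ of $\cE^{\otimes j}$ is sent by $p^{\otimes j}$ to a nonzero constant. Then a multiple of $(\mathrm{id}\otimes p^{\otimes(j-1)})(\sigma)$ splits $p$, a contradiction.
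\end{proof}

\section{Reduction}\label{sec:reduction}

The next proposition removes denominators at the cost of one dimension. It reduces Theorem~\ref{thm:main-Q} to Theorem~\ref{thm:main}.

\begin{prop}\label{prop:reduction}
Let $D$ be a $\Q$-Cartier $\Q$-divisor on a normal projective variety $T$. Then there are a smooth projective variety $T'$ of dimension $\dim T+1$ and a Cartier divisor $L$ on $T'$ such that $R(T',L)\cong R(T,D)$.
\end{prop}
\begin{proof}
Pulling $D$ back to a resolution does not change $R(T,D)$, so we may assume that $T$ is smooth. Choose $r\geq 1$ with $rD$ integral. For each component $P$ of $D$, let $E_P$ be the divisor over $T\times\PP^1$ obtained by the weighted blow-up at the generic point of $P\times\{0\}$, with weight $r$ on an equation of $P$ and weight $1$ on the coordinate of $\PP^1$. Let $T'\to T\times\PP^1$ be a smooth projective model containing every $E_P$, and let $f\colon T'\to T$ be the induced morphism. Set $L:=\lceil f^*D\rceil$.

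Every prime divisor $P\subset T$ is dominated by a prime divisor of $T'$ along which $L$ and $f^*D$ have the same coefficient. Indeed, if $P$ is a component of $D$, then $E_P$ has this property because $\ord_{E_P}(f^*P)=r$. Otherwise any divisor dominating $P$ has it.

Since $L$ is vertical, an element of $H^0(T',mL)$ is constant on a general fiber of $f$, so it is a function $\varphi\in\C(T)$. The previous paragraph gives $\operatorname{div}(\varphi)+mD\ge0$ if $\varphi\neq0$. Conversely, this inequality implies $\varphi\in H^0(T',mL)$, as $L\ge f^*D$.
\end{proof}

\section{Preliminaries on semi-abelian schemes}\label{sec:semiabelian}

\noindent\textbf{Extensions by $\Gm$.}
Let $Y$ be a smooth projective variety and let $A\to Y$ be a projective abelian scheme of relative dimension $g$. Let $\cP$ be a line bundle on $A$ which is trivialized along the zero section and algebraically trivial on every fiber. By the Barsotti--Weil formula \cite[Section 18]{Oor66}, the $\Gm$-torsor $G$ associated to $\cP$ is a commutative group scheme over $Y$, and there is an exact sequence
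\[
0\to\Gm\to G\to A\to0.
\]
The group scheme $G$ acts over $Y$ on $W:=G\times^{\Gm}\PP^1\cong\PP(\cO_A\oplus\cP)$, which is smooth and projective over $Y$ with connected fibers of dimension $g+1$. Setting $\omega_G:=(\Lie G)^\vee$ and $\omega_A:=(\Lie A)^\vee$, we obtain an exact sequence of vector bundles
\begin{equation}\label{eq:omega}
0\to\omega_A\to\omega_G\to\cO_Y\to0.
\end{equation}

\begin{thm}[{\cite[Chapter I, Sections 1--2]{MM74}}]\label{thm:MM}
Let $A_0$ be an abelian variety with dual $\widehat A_0$. Take $Y=\widehat A_0$ and $A=A_0\times\widehat A_0$, and let $\cP$ be the Poincar\'e bundle. Then the torsor of splittings of \eqref{eq:omega} is the universal vector extension of $\widehat A_0$. In particular, the pushout of \eqref{eq:omega} along any nonzero linear form $\omega_{A_0}\to\C$ is a non-split extension of $\cO_Y$ by $\cO_Y$.
\end{thm}

\noindent\textbf{Foliations tangent to the orbits.}
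We keep the notation $Y,A,G,W$ from the beginning of this section.

\begin{prop}\label{prop:foliation}
Let $Z\to Y$ be a morphism from a smooth projective variety, let $N\ge1$, and let $q\colon\omega_G^{\oplus N}\to M$ be a surjection onto a line bundle on $Z$. Assume that the restriction of $q$ to $\omega_A^{\oplus N}$ is not identically zero. Set
\[
X:=Z\times_YW\times_Y\dots\times_YW\qquad(N\text{ copies of }W),
\]
and let $\pi\colon X\to Z$ be the projection. Then $X$ is a smooth projective variety of dimension $\dim Z+N(g+1)$, and it carries a canonical rank one foliation $\cF$ with $\cO_X(K_{\cF})\cong\pi^*M$. In particular, $R(X,K_{\cF})\cong R(Z,M)$.
\end{prop}
\begin{proof}
The morphism $\pi$ is smooth and projective with connected fibers. This gives the assertions on $X$, and shows that the last assertion follows from the previous one. Write $G^N$ and $A^N$ for the pullbacks to $Z$ of the $N$-fold fiber powers. The dual of $q$ and the action of $G^N$ on $X$ give a morphism
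\[
\pi^*M^{-1}\to\pi^*\Lie(G^N)\to TX.
\]
Let $\cF$ be its image. Let $Z_0\subsetneq Z$ be the zero locus of the restriction of $q$ to $\omega_A^{\oplus N}$.

\medskip

\noindent\textbf{Step 1.} We find a local normal form. Fix $x\in X$. On a small analytic neighborhood $V$ of $\pi(x)$, complete the standard basis of $\Lie(\Gm^N)$ to a frame of $\Lie(G^N)$ by sections $\xi_1,\dots,\xi_{Ng}$. Choose a section $\sigma$ of $G^N$ over $V$ such that $\sigma(\pi(x))$ and $x$ have the same image in $A^N$. For $z\in V$, $w$ in a small ball of $\C^{Ng}$, and $t\in(\PP^1)^N$, the map
\[
(z,w,t)\longmapsto\Big[\exp\Big(\sum_j w_j\xi_j(z)\Big)\cdot\sigma(z),\ t\Big]\in G^N\times^{\Gm^N}(\PP^1)^N=X
\]
is an isomorphism onto a neighborhood of $x$. After replacing some $t_i$ by $t_i^{-1}$, we may assume that every $t_i(x)$ is finite. As $G^N$ is commutative, $\xi_j$ acts as $\partial/\partial w_j$. Thus $\cF$ is generated near $x$ by
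\begin{equation}\label{eq:normal-form}
v=\sum_{j=1}^{Ng}u_j(z)\frac{\partial}{\partial w_j}+\sum_{i=1}^N\tau_i(z)\,t_i\frac{\partial}{\partial t_i}.
\end{equation}
The functions $u_j$ and $\tau_i$ have no common zero, since $q$ is surjective. The common zero locus of the $u_j$ is $Z_0\cap V$.

\medskip

\noindent\textbf{Step 2.} We compute $K_{\cF}$. At a zero of $v$ every $u_j$ vanishes, so some $\tau_i$ does not vanish, and therefore $t_i=0$. Hence the zero locus of $v$ lies in $\pi^{-1}(Z_0)\cap\{t_1\cdots t_N=0\}$, which has codimension at least two. It follows that $\cF$ is saturated and isomorphic to $\pi^*M^{-1}$.

\medskip

\noindent\textbf{Step 3.} We show that $\cF$ is canonical. Otherwise, there are a smooth model $\mu\colon X'\to X$ and a prime divisor $E\subset X'$ along which the local generators of $\cF$ vanish. We work near a general point $x'\in E$ and use \eqref{eq:normal-form} at $x:=\mu(x')$. Let $c$ be as in Lemma~\ref{lem:euler}.

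Each $u_j=v(w_j)$ vanishes along $E$, so $\tau_i(x)\ne0$ for some $i$. Since $v(t_i)/t_i=\tau_i$, Lemma~\ref{lem:euler} gives $c\ne0$. As $Z_0\ne Z$, some $u_j$ is not identically zero. We have $v(u_j)=0$, so Lemma~\ref{lem:euler} gives $c\cdot\ord_E(u_j)=0$. This contradicts $\ord_E(u_j)>0$.
\end{proof}

\noindent\textbf{A bundle without tensor sections.}
The following data are chosen once, independently of $T$ and $L$.

\begin{prop}\label{prop:base}
There are a smooth projective surface $Y$, a projective abelian scheme $A\to Y$ of relative dimension $4$, a line bundle $\cP$ as above, and a surjection $\omega_A\to K$ onto a line bundle, such that the pushout
\[
0\to K\to\cE\to\cO_Y\to0
\]
of \eqref{eq:omega} has the following properties: $\cE$ is nef, and $H^0(Y,\cE^{\otimes j})=0$ for all $j>0$.
\end{prop}
\begin{proof}
\textbf{Step 1.} We recall a classical family of abelian fourfolds; see \cite[Chapter 9]{BL04}. Let $B$ be a quaternion division algebra over a real quadratic field which splits at both real places. Write $\alpha\mapsto(\alpha_1,\alpha_2)$ for the embedding $B\subset M_2(\mathbb R)^2$. Let $\Lambda\subset B$ be a maximal order, and let $\Gamma$ be a torsion-free subgroup of finite index in the group of elements of $\Lambda$ of reduced norm one. Then $\Gamma$ is a cocompact lattice in $\mathrm{SL}_2(\mathbb R)^2$ with dense image in each factor, and $S:=\Gamma\backslash\mathbb H^2$ is a smooth projective surface, where $\mathbb H$ is the upper half plane. The tori
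\[
(\C^2\oplus\C^2)\Big/\Big\{\Big(\alpha_1\binom{z_1}{1},\ \alpha_2\binom{z_2}{1}\Big)\ \Big|\ \alpha\in\Lambda\Big\},\qquad(z_1,z_2)\in\mathbb H^2,
\]
descend to a projective abelian scheme $A_S\to S$. In this descent, $\gamma\in\Gamma$ acts on the $i$-th summand $\C^2$ by the scalar $(c_iz_i+d_i)^{-1}$, where $(c_i,d_i)$ is the second row of $\gamma_i$.

Consequently, $\omega_{A_S}$ has a rank one direct summand $K$ such that the sections of $K^k$ are the holomorphic functions $f$ on $\mathbb H^2$ with
\[
f(\gamma z)=(c_1z_1+d_1)^kf(z)\qquad\text{for all }\gamma\in\Gamma.
\]
The metric $|f|^2\operatorname{Im}z_1$ on $K$ has semipositive curvature, so $K$ is nef.

\medskip

\noindent\textbf{Step 2.} We verify the well-known vanishing $H^0(S,K^k)=0$ for $k>0$. Given a section $f$, the function $\phi:=|f|^2(\operatorname{Im}z_1)^k$ is $\Gamma$-invariant, so it attains its maximum at some point $(a,b)$. By the maximum principle, $f(a,\cdot)$ is constant. Hence $\phi$ is maximal along $\{a\}\times\mathbb H$ and along all of its $\Gamma$-translates. Their union is dense, so $\phi$ is constant. Since $\log\operatorname{Im}z_1$ is not harmonic, this forces $f=0$.

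\medskip

\noindent\textbf{Step 3.} We construct $Y$. The total space $\widehat A_S$ of the dual abelian scheme is a smooth projective sixfold. Over $\widehat A_S$, consider the abelian scheme $A_S\times_S\widehat A_S$ with its Poincar\'e bundle. The pushout of \eqref{eq:omega} along $\omega_{A_S}\to K$ defines a class $\eta\in H^1(\widehat A_S,K)$. Its restriction to a fiber of $\widehat A_S\to S$ is nonzero by Theorem~\ref{thm:MM}, so $\eta\neq0$.

If $V$ is a smooth projective subvariety of $\widehat A_S$ of dimension at least two and $H\subset V$ is a sufficiently ample divisor, then $H^1(V,K(-H))=0$ by Serre duality and Serre vanishing. So $H^1(V,K)\to H^1(H,K)$ is injective. Cutting $\widehat A_S$ successively by four general such divisors, we obtain a smooth surface $Y$ with $\eta|_Y\ne0$. Let $A$ and $\cP$ be the restrictions to $Y$ of the data above.

The surface $Y$ meets every fiber of $\widehat A_S\to S$, so $Y\to S$ is surjective and generically finite. The norm of a nonzero section of $K^k$ on $Y$ would be a nonzero section of a positive power of $K$ on $S$. Thus $H^0(Y,K^k)=0$ for $k>0$ by Step 2, and Lemma~\ref{lem:tensor} applies. Finally, $\cE$ is nef because it is an extension of nef line bundles.
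\end{proof}

\section{The line bundle case}\label{sec:line-bundle}

In this section, $Y,A,G,K,\cE$ are as in Proposition~\ref{prop:base}. By construction, there is a surjection $\omega_G\to\cE$ which maps $\omega_A$ onto $K$.

\begin{prop}\label{prop:line-bundle}
Let $L$ be a line bundle on a smooth projective variety $T$ of dimension $d\ge1$, and set $N:=2d+1$. Then there are a smooth projective variety $Z$ of dimension $3d+2$, a morphism $Z\to Y$, and a surjection $q\colon\omega_G^{\oplus N}\to M$ onto a line bundle on $Z$, such that
\begin{enumerate}
\item $M$ is nef,
\item the restriction of $q$ to $\omega_A^{\oplus N}$ is not identically zero, and
\item $R(Z,M)\cong R(T,L)$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1.} We embed $L$ in a globally generated bundle. Choose a very ample line bundle $H$ such that $L\otimes H$ is globally generated. Any $d+1$ general sections of $H$ have no common zero, so they define an exact sequence of vector bundles
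\[
0\to L\to\cQ\to\cR\to0,\qquad\cQ:=(L\otimes H)^{\oplus(d+1)},
\]
in which $\cR$ has rank $d$. A globally generated bundle of rank $r$ on a $d$-fold is generated by $r+d$ general sections. We may therefore fix a surjection $\cO_T^{\oplus N}\to\cQ$.

\medskip

\noindent\textbf{Step 2.} We construct $Z$, $M$, and $q$. On $Y\times T$, the line bundle $K\boxtimes L$ is a subbundle of $\cE\boxtimes\cQ$. Define
\[
\cV:=(\cE\boxtimes\cQ)/(K\boxtimes L),\qquad Z:=\PP(\cV),\qquad M:=\cO_Z(1).
\]
The bundle $\cV$ has rank $2d+1$, so $\dim Z=2+d+2d=3d+2$. Let $q$ be the composition of the surjections
\[
\omega_G^{\oplus N}\to\cE^{\oplus N}\to\cE\boxtimes\cQ\to\cV\to M.
\]
As $M$ is a quotient of the pullback of the nef bundle $\cE^{\oplus N}$, we get (1). The image of $\omega_A^{\oplus N}$ in $\cV$ is the nonzero subbundle $K\boxtimes\cR$. A general rank one quotient of a fiber of $\cV$ does not annihilate it, which gives (2).

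\medskip

\noindent\textbf{Step 3.} We compute the sections. Since $\cE/K=\cO_Y$, there is an exact sequence
\[
0\to\cO_Y\boxtimes L\to\cV\to\cE\boxtimes\cR\to0.
\]
Hence $\Sym^m\cV$ contains $\cO_Y\boxtimes L^m$, and the quotient has a filtration with graded pieces
\[
(\cO_Y\boxtimes L^{m-j})\otimes\Sym^j(\cE\boxtimes\cR),\qquad1\le j\le m.
\]
In characteristic zero, the $j$-th piece is a direct summand of $\cE^{\otimes j}\boxtimes(L^{m-j}\otimes\cR^{\otimes j})$. By the K\"unneth formula and Proposition~\ref{prop:base}, this bundle has no nonzero section. Therefore
\[
H^0(Z,M^m)=H^0(Y\times T,\Sym^m\cV)=H^0(Y\times T,\cO_Y\boxtimes L^m)=H^0(T,L^m).
\]
These identifications come from the morphism of algebras $\Sym(\cO_Y\boxtimes L)\to\Sym\cV$, so they respect products. This proves (3).
\end{proof}

\section{The polarized surface case}\label{sec:polarized}

This section is used only for Theorem~\ref{thm:polarized}. For a rank two bundle $V$ of degree zero on a smooth projective curve $C$, let $H$ and $F$ be the tautological class and the fiber class of $S=\PP(V)$. Then $H^2=F^2=0$, $H\cdot F=1$, and $K_{S/C}\equiv-2H$.

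\begin{lem}\label{lem:ruled}
Given $d_0,e_0>0$, one can choose $C$ and $V$ so that every irreducible curve $\Sigma\equiv dH+eF$ on $S$ with $1\le d\le d_0$ satisfies $e\ge e_0$, and so that $H$ is nef.
\end{lem}
\begin{proof}
By Mumford's example \cite[Chapter I, Example 10.6]{Har70}, there is such a ruled surface $S_0\to C_0$ whose tautological class $H_0$ is positive on every curve. Fix a prime $\ell\ge e_0$. Let $C\to C_0$ be a cyclic cover of degree $\ell$ with sufficiently many branch points, and set $S:=S_0\times_{C_0}C$. Then $H$ is nef.

Let $\Sigma_0\subset S_0$ be the image of $\Sigma$. The degree of $\Sigma\to\Sigma_0$ is $\ell$ or $1$. In the first case, $e=\ell\,H_0\cdot\Sigma_0\ge e_0$. In the second case, $\Sigma_0$ has degree $\ell d$ over $C_0$ and $H_0\cdot\Sigma_0=e$, so
\[
2g(C)-2\le2p_a(\Sigma_0)-2=2e(\ell d-1)+\ell d\,(2g(C_0)-2).
\]
This forces $e\ge e_0$ once $g(C)$ is large in terms of $\ell,d_0,e_0$, and $g(C_0)$.
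\end{proof}

Fix positive rational numbers $t_i=s_i/r_i$ in lowest terms, for $i=1,2$. Choose two points of $S$ on distinct fibers. At each of them, take coordinates $(x,y)$ from a local trivialization of $S\to C$, where $x$ is a coordinate on $C$. Let $X\to S$ be the weighted blow-up of the two points with weights $(r_i,s_i)$ on $(x,y)$. The surface $X$ has cyclic quotient singularities. Let $E_i$ be the exceptional curves and set $G_i:=r_iE_i$. Then the two special fibers have the form $R_i+G_i$ with $R_i$ irreducible, $s_iG_i$ is Cartier, and
\[
G_i^2=-\frac1{t_i},\qquad K_{X/C}\equiv-2H+\sum_i\Big(t_i+1-\frac1{r_i}\Big)G_i.
\]
The foliation $\cF$ induced by $X\to C$ satisfies
\begin{equation}\label{eq:KF}
K_{\cF}=K_{X/C}-\sum_i(r_i-1)E_i\equiv-2H+\sum_it_iG_i.
\end{equation}

\begin{prop}\label{prop:polarized}
\begin{enumerate}
\item The foliation $\cF$ is canonical.
\item Fix rational numbers $p>0$, $q$, $\nu_1$, $\nu_2$ such that $D:=pH+qF-\sum_it_i\nu_iG_i$ satisfies $D^2=2pq-\sum_it_i\nu_i^2>0$. Then there are $d_0,e_0$, depending only on these numbers and on $t_1,t_2$, with the following property. If $S$ is as in Lemma~\ref{lem:ruled}, then $D\cdot\Sigma>0$ for every irreducible curve $\Sigma\subset X$ dominating $C$.
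\end{enumerate}
\end{prop}
\begin{proof}
(1) An exceptional divisor $E$ over $X$ lies over a point of $C$. Use coordinates $(x,y)$ as above near the corresponding fiber, so that $\ord_E(x)>0$. The vector field $v:=y\,\partial/\partial y$ lifts to a section of $\cF$ near this fiber, with zero divisor $\Delta\ge0$. The discrepancy of $E$ is $\ord_E(\Delta)-\ord_E(v)$. If it were negative, then $v$ would vanish along $E$. Lemma~\ref{lem:euler} would then give $c\cdot\ord_E(y)=1$ and $c\cdot\ord_E(x)=0$, which is impossible.

(2) Write $\Sigma\equiv dH+eF-\sum_it_i\mu_iG_i$. Then $d\geq 1$, $e\ge0$, and $\mu_i=\Sigma\cdot G_i\in[0,d]$. Adjunction and the Riemann--Hurwitz formula for the normalization $\Sigma^\nu\to C$ give
\[
(K_X+\Sigma)\cdot\Sigma\ge\deg K_{\Sigma^\nu}\ge d\deg K_C,
\]
that is, $(K_{X/C}+\Sigma)\cdot\Sigma\ge0$. With $\theta:=t_1+t_2+2$, this implies $2de\ge\sum_it_i\mu_i^2-\theta d$. Therefore
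\[
D\cdot\Sigma=pe+qd-\sum_it_i\nu_i\mu_i\ge\frac p{2d}\sum_it_i\Big(\mu_i-\frac{\nu_id}p\Big)^2+\frac{d\,D^2}{2p}-\frac{p\theta}2.
\]
The right-hand side is positive for $d>d_0:=p^2\theta/D^2$. For $d\le d_0$, we have
\[
D\cdot\Sigma\ge pe_0-d_0\Big(|q|+\sum_it_i|\nu_i|\Big),
\]
which is positive when $e_0$ is large.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Z,M,q$ from Proposition~\ref{prop:line-bundle}, and pull them back to $Z\times\PP^{n-13d-7}$. This preserves properties (1)--(3). Proposition~\ref{prop:foliation}, with $g=4$ and $N=2d+1$, gives a canonical foliation $\cF$ on a smooth projective variety $X$ of dimension
\[
(3d+2)+(n-13d-7)+5(2d+1)=n.
\]
The divisor $K_{\cF}$ is the pullback of $M$, so it is nef, and $R(X,K_{\cF})\cong R(Z,M)\cong R(T,L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-Q}]
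Apply Theorem~\ref{thm:main} to the pair $(T',L)$ given by Proposition~\ref{prop:reduction}, noting that $13(d+1)+7=13d+20$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
Apply Theorem~\ref{thm:main} to a line bundle of order $I$ on an elliptic curve.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:others}]
(1) Given $v\in\Q_{>0}$, apply Theorem~\ref{thm:main-Q} to $T=\PP^1$ and $D=v\cdot[0]$. Then $h^0(X,mK_{\cF})=\lfloor mv\rfloor+1$.

(2) Apply Theorem~\ref{thm:main} to a line bundle of irrational volume on a smooth projective threefold. Such a line bundle is given by Cutkosky's construction \cite[Section 2.3.B]{Laz04}.

(3) Let $T$ be an elliptic curve and let $\{L_u\}$ be the Poincar\'e family over $\operatorname{Pic}^0(T)$. In Step 1 of the proof of Proposition~\ref{prop:line-bundle}, fix $H$ of degree $3$ and two sections of $H$ without common zero. The spaces $H^0(T,L_u\otimes H)$ form a vector bundle on $\operatorname{Pic}^0(T)$. Hence a surjection $\cO_T^{\oplus3}\to(L_u\otimes H)^{\oplus2}$ at one parameter extends over a Zariski open neighborhood $U$ of that parameter. The remaining constructions in Propositions~\ref{prop:line-bundle} and~\ref{prop:foliation} involve no further choices, so they can be performed over $U$. We obtain a smooth projective family of canonical foliations $(X_u,\cF_u)$ with $R(X_u,K_{\cF_u})\cong R(T,L_u)$. The Kodaira dimension is $0$ if $L_u$ is torsion, and $-\infty$ otherwise.
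\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
Consider the situation of Theorem~\ref{thm:MM} with $A_0$ an elliptic curve. Then $\omega_G$ is the non-split extension of $\cO_Y$ by $\cO_Y$, and $S:=\PP(\omega_G)$ is Serre's ruled surface. Let $F$ be a fiber, and let $C\in|\cO_S(1)|$ be the zero locus of $\omega_A\to\cO_S(1)$. By \cite[Theorems 5 and 9]{Ati57}, we have $h^0(S,mC)=h^0(Y,\Sym^m\omega_G)=1$ for every $m\ge0$.

For $k\ge1$, the divisor $kC+3F$ is ample. It is also base point free, because its direct image on $Y$ is an iterated extension of line bundles of degree $3$, and so is globally generated. Let $Z\in|aC+3F|$ be a general member. Then $Z$ is a smooth connected curve different from $C$, and $M:=\cO_S(C)|_Z$ has degree $3$. For $0\le m<a$, the divisor $Z-mC$ is ample, so $H^0(S,mC-Z)=H^1(S,mC-Z)=0$ by Kodaira vanishing. Thus $h^0(Z,M^m)=1$.

Now apply Proposition~\ref{prop:foliation} to $\omega_G\to M$, with $g=N=1$. We obtain a threefold on which $K_{\cF}$ is the pullback of the ample line bundle $M$.
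\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polarized}]
Choose integers $m\ge5$ and $1\le b\le m/2$ with $b\equiv m\pmod2$. Set
\[
a:=m+1-2b,\qquad k:=\frac{m-b}2,\qquad t_1:=\frac a{m-1},\qquad t_2:=\frac b{m-2}.
\]
On the surface $X$ of Section~\ref{sec:polarized}, let $M:=mH+kF-aG_1-bG_2$. This divisor is Cartier, since $s_1\mid a$ and $s_2\mid b$. Using \eqref{eq:KF} and $2k=a+b-1$, we find
\begin{gather*}
M^2=2mk-a(m-1)-b(m-2)=1,\qquad K_{\cF}\cdot M=-2k+a+b=1,\\
(K_{\cF}+M)^2=3-t_1-t_2>0.
\end{gather*}
The degrees of $M$ on $R_1,R_2,G_1,G_2$ are $1,2,m-1,m-2$, and $K_{\cF}$ has degree $-1$ on each of these. Hence $M$ is positive, and $K_{\cF}+M$ is non-negative, on all vertical curves.

By Proposition~\ref{prop:polarized}, $\cF$ is canonical, and we may choose $S$ so that both $M$ and $K_{\cF}+M$ are positive on all horizontal curves. Then $M$ is ample by the Nakai--Moishezon criterion, and $K_{\cF}+M$ is nef. Consequently,
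\[
\vol(K_{\cF}+M)=3-\frac{m+1-2b}{m-1}-\frac b{m-2}.
\]
Given $\beta\in[0,\frac12]$, let $m\to\infty$ with $b/m\to\beta$. The volumes converge to $2+\beta$.
\end{proof}

\end{document}
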